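\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{prop}{Proposition}[section]
\newtheorem{theo}[prop]{Theorem}
\newtheorem{lemm}[prop]{Lemma}
\newtheorem{coro}[prop]{Corollary}
\newtheorem{rema}[prop]{Remark}
\newtheorem{defi}[prop]{Definition}
\newcommand{\be}{\begin{equation}}
\newcommand{\ee}{\end{equation}}
\newcommand{\IC}{\mathbb{C}}
\newcommand{\IR}{\mathbb{R}}
\newcommand{\IZ}{\mathbb{Z}}
\newcommand{\IH}{\mathbb{H}}
\newcommand{\CE}{\mathcal{E}}
\newcommand{\CO}{\mathcal{O}}
\newcommand{\CP}{\mathcal{P}}
\newcommand{\CT}{\mathcal{T}}
\newcommand{\ft}{\mathfrak{t}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fc}{\mathfrak{c}}
\newcommand{\fsl}{\mathfrak{sl}}
\newcommand{\bfe}{\mathbf{e}}
\newcommand{\bff}{\mathbf{f}}
\newcommand{\bfh}{\mathbf{h}}
\newcommand{\wM}{\widetilde M}
\newcommand{\wK}{\widetilde K}
\newcommand{\wT}{\widetilde{\mathcal T}}
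\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Gr}{Gr}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Bun}{Bun}
\DeclareMathOperator{\Aut}{Aut}

\title[Hamiltonian Symmetries of Hitchin Systems]
{Hamiltonian Symmetries and The Chern Filtration of Hitchin Systems for Semisimple Groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Hausel, Mellit, Minets and Schiffmann discovered that Hamiltonian vector fields on the
plane act on the cohomology of moduli spaces of $GL_n$-Higgs bundles. This paper finds
the corresponding symmetry for an arbitrary semisimple group. Over the anisotropic locus,
tautological classes and logarithms of Hecke operators are shown to obey the Poisson
bracket of Weyl invariant functions on $\ft\times\ft$. The action is defined on the
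perverse graded Hitchin complex itself, hence on the graded cohomology of every
anisotropic fiber. It implies that the perverse and Chern filtrations agree on the
tautological ring, and it produces explicit tautological relations in every Lie type.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}\label{intro}

\subsection{Overview}\label{overview}
Let $C$ be a connected smooth projective curve of genus $g$ over $\IC$, and $L$ a line
bundle on $C$ of degree at least $2g$. Let $G$ be a connected semisimple group of rank $r$,
with Cartan subalgebra $\ft$ and Weyl group $W$. Put $\fc=\ft/W$, and let $\fc_L$ be the
twist of $\fc$ by $L$.

\begin{defi}\label{higgsdef}
A Higgs bundle is a principal $G$-bundle $E$ on $C$ together with a section $\varphi$ of
$\ad(E)\otimes L$. Its characteristic is the image of $\varphi$ in $H^0(C,\fc_L)$.
A characteristic is anisotropic if it does not lift to the analogous space of any proper
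Levi subgroup of $G$.
\end{defi}

Anisotropic characteristics form an open set $A\subset H^0(C,\fc_L)$, which is assumed
nonempty. The Higgs bundles lying over $A$ are stable, and they form a smooth
Deligne--Mumford stack $M$. The Hitchin map $h:M\to A$ is proper, and the inverse of the
determinant of cohomology of $\ad(E)$ is relatively ample on the coarse moduli space
\cite{Fa,Ni,Ngo}. The decomposition theorem \cite{BBD} shows that $K=Rh_*\IC[\dim M]$ is
noncanonically isomorphic to
\[
\Gr K=\bigoplus_j K_j[-j],\qquad K_j={}^p\mathcal H^j(K).
\]
The universal bundle $\CE$ on $M\times C$ gives tautological classes
\[
\psi_Q(\gamma)=\int_C Q(\CE)\,\gamma\ \in H^*(M),\qquad Q\in\IC[\ft]^W,\quad \gamma\in H^*(C).
\]
The interaction of these classes with the perverse grading, and with Hecke modifications,
has been studied from several directions.
\begin{itemize}
\item[$\bullet$] For $GL_n$, Hausel, Mellit, Minets and Schiffmann \cite{HMMS} showed that
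tautological classes and Hecke operators give an action of the Lie algebra $\mathcal H_2$
of polynomial Hamiltonian vector fields on the plane. They deduced the equality $P=C$ of
the perverse and Chern filtrations, and with it the $P=W$ conjecture. An earlier
Hamiltonian action, on the Chow group of a Jacobian, is due to Polishchuk \cite{Po}.
\item[$\bullet$] Again for $GL_n$, Maulik and Shen \cite{MS} bounded the perversity of
tautological classes at the level of sheaves. Maulik, Shen and Yin \cite{MSY} obtained
such bounds from Fourier transforms.
\item[$\bullet$] For general $G$, Yun \cite{Y1} constructed an action of the graded double
affine Hecke algebra on the parabolic Hitchin complex. On the stable part he proved that
Langlands duality exchanges Chern classes with the lattice action \cite{Y2}. For
homogeneous affine Springer fibers, Oblomkov and Yun \cite{OY} used the perverse filtration
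to degenerate this action to one of a rational Cherednik algebra.
\item[$\bullet$] Su \cite{Su} recently proved $P=W$ for generic character varieties of
punctured curves and all reductive groups. His proof constructs an $\fsl_2$-triple whose
lowering operator is the integral over $C$ of the square of a logarithm of monodromy.
\end{itemize}

This leaves the question whether the full Hamiltonian symmetry exists outside type $A$,
and which algebra should replace $\mathcal H_2$. The construction of \cite{HMMS} does not
answer it, since it represents Higgs bundles as sheaves on a surface and verifies the
relations on tautological cohomology. The purpose of this paper is to answer the question
for every semisimple group. The relations are established between morphisms of complexes,
so no generation statement for cohomology is required.

\subsection{Construction results}\label{results}
Denote the points of $\ft\times\ft$ by $(y,p)$. Choose a basis $\nu_1,\ldots,\nu_r$ of
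$\ft_\IR$ which is orthonormal for the Killing form $(\ ,\ )$, and let $y_a,p_a$ be the
resulting coordinates. The ring $\CO=\IC[\ft\times\ft]^W$ carries the Poisson bracket with
$\{p_a,y_b\}=\delta_{ab}$. Let $\CP\subset\CO$ be the Poisson subalgebra generated by all
functions $Q(y)$ and $Q(p)$ with $Q\in\IC[\ft]^W$. Then $\CP\otimes H^*(C)$ is a Lie
superalgebra, with bracket $[F\otimes\gamma,F'\otimes\gamma']=\{F,F'\}\otimes\gamma\gamma'$.

An endomorphism of $K$ has perverse degree at most $m$ if it raises the index $j$ by at
most $m$. Its leading part is an endomorphism of $\Gr K$, called its symbol; see
section (\ref{symbols}). The main result, proven in section (\ref{hamsect}), is as follows.

\begin{theo}\label{mainthm}
There are operators $D_F(\gamma)\in\End^*(\Gr K)$, bilinear in $F\in\CO$ and
$\gamma\in H^*(C)$, with the following properties.

$(i)$ If $F$ has degree $m$ in $y$ and degree $l$ in $p$, then $D_F(\gamma)$ has
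cohomological degree $2m+\deg\gamma-2$ and raises $j$ by $m-l$.

$(ii)$ If $Q\in\IC[\ft]^W$ is homogeneous of degree $m$, then cup product with
$\psi_Q(\gamma)$ has perverse degree at most $m$, and its symbol is $D_{Q(y)}(\gamma)$.

$(iii)$ For all $F\in\CO$ and $F'\in\CP$ the supercommutator is
\be\label{eq:main}
[D_F(\gamma),D_{F'}(\gamma')]=D_{\{F,F'\}}(\gamma\gamma').
\ee
In particular $\CP\otimes H^*(C)$ acts on $\Gr K$.

$(iv)$ The operators
\[
\bfe=D_{(y,y)/2}(1),\qquad \bfh=D_{(y,p)}(1),\qquad \bff=D_{-(p,p)/2}(1)
\]
form an $\fsl_2$-triple, and $\bfh$ acts on $K_j$ as multiplication by $j$.
\end{theo}

By construction the $D_{Q(p)}(\gamma)$ are symbols of invariant polynomials in logarithms
of Hecke operators. The proof rests on two ingredients in addition to Yun's action.
Lemma (\ref{tautcomm}) gives an exact commutation rule between the Hecke algebra and all
tautological classes. Proposition (\ref{degreeone}) derives the necessary perversity bounds
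from the Hodge--Riemann relations, without using a support theorem.

For a locally closed subvariety $S\subset A$ put $M_S=h^{-1}(S)$. The perverse truncations
of $K$ induce a filtration $P_\bullet$ on $H^*(M_S)$, whose associated graded is the
cohomology of $\Gr K|_S$. For a point $S$, this is the way in which the perverse filtration
on a fiber is defined in \cite{MY}.

\begin{coro}\label{fibercoro}
The Lie superalgebra $\CP\otimes H^*(C)$ acts on $\Gr^PH^*(M_S)$ for every $S$, compatibly
with restriction. Conjugation by $e^{\bfe}e^{-\bff}e^{\bfe}$ sends $D_{F(y,p)}(\gamma)$ to
$D_{F(p,-y)}(\gamma)$. It therefore exchanges tautological classes and Hecke operators.
\end{coro}

Section (\ref{applications}) contains three applications. Let $\CT\subset H^*(M_S)$ be the
subring generated by the tautological classes. Its Chern filtration $\CT_m$ is spanned by
the products $\psi_{Q_1}(\gamma_1)\cdots\psi_{Q_n}(\gamma_n)$ with $\sum\deg Q_i\leq m$.
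Let $\Phi^+$ be the set of positive roots and put
\[
d=r(g-1)+|\Phi^+|\deg L,
\]
which is the relative dimension of $h$.

\begin{theo}\label{PCthm}
For every locally closed $S\subset A$ and every $m$,
\[
\CT_m=\CT\cap P_{m-d}H^*(M_S).
\]
\end{theo}

Next, let $\mathfrak F$ be the free supercommutative algebra on the vector space
$\IC[\ft]^W_{>0}\otimes H^*(C)$, with generators again written $\psi_Q(\gamma)$. For a
constant $Q$ put $\psi_Q(\gamma)=Q\int_C\gamma$. The algebra $\mathfrak F$ maps onto
$\Gr\CT=\bigoplus\CT_m/\CT_{m-1}$. Write $k=c_1(T_C)$ and $u=c_1(L)$, and let $\mathbf F$ be
the differential operator of order two on $\mathfrak F$ determined by $\mathbf F(1)=0$ and
\be\label{eq:diffop}
\begin{aligned}
&\mathbf F(\psi_Q(\gamma))=\psi_{Q^\natural}(u\gamma)-\tfrac12\psi_{\nabla^2Q}(k\gamma),
\qquad Q^\natural=\sum_{\beta\in\Phi^+}\frac{(\nabla\beta,\nabla Q)}{\beta},\\
&[[\mathbf F,\psi_Q(\gamma)],\psi_{Q'}(\gamma')]=-\psi_{(\nabla Q,\nabla Q')}(\gamma\gamma').
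\end{aligned}
\ee
This is an analogue, for the root system of $G$, of the operator of \cite{Po}.

\begin{coro}\label{relcoro}
For every $S$, the kernel of $\mathfrak F\to\Gr\CT$ contains $\psi_{(y,y)/2}(1)^{d+1}$ and
is stable under $\mathbf F$.
\end{coro}

The last application concerns character varieties. Fix distinct points
$x_1,\ldots,x_n\in C$ with $n\geq2$, and regular elements $\xi_1,\ldots,\xi_n\in\ft_\IR$.
Suppose that $\sum_i\varpi(w_i\xi_i)\neq0$ for all fundamental weights $\varpi$ and all
$w_i\in W$.

\begin{coro}\label{charcoro}
Let $M_{\rm B}$ be the $G$-character variety of $C\setminus\{x_1,\ldots,x_n\}$ with local
monodromies conjugate to $\exp\xi_i$. Then $\CP\otimes H^*(C)$ acts on the associated graded
of $H^*(M_{\rm B})$ for the weight filtration, extending the action of the tautological classes.
\end{coro}

\begin{rema}\label{scope}
$(i)$ One has $\CP=\CO$ if all simple factors of $G$ are classical or of type $G_2$.
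Indeed, $\CO$ is then generated by polarizations of invariants, or in type $D$ by generalized
polarizations \cite{We,Wa,Hu}, and these are iterated Poisson brackets. In types $F_4$ and
$E_n$, relation \eqref{eq:main} is not claimed when both $F$ and $F'$ lie outside $\CP$.

$(ii)$ The hypotheses of anisotropy and $\deg L\geq2g$ are used in the proof. Nothing is
asserted about singular moduli spaces, or about the canonical twist on an unpunctured
curve, which \cite{HMMS} treat for $GL_n$.
\end{rema}

{\bf Notation and Conventions}.
Cohomology has complex coefficients, and Tate twists are omitted. Sheaves on a
Deligne--Mumford stack are pushed to the coarse space when Hodge theory is applied.
For a constructible complex $N$ we write $\End^*(N)=\bigoplus_i\Hom(N,N[i])$, which is a
finite dimensional algebra. A cohomology class is identified with its cup product operator.
We fix a maximal torus $T$ and a Borel subgroup $B\supset T$ whose roots are $\Phi^+$.
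The coroot lattice is $\Lambda$, and $t^\nu$ denotes $\nu\in\Lambda$ viewed as a translation.
For $\nu\in\ft$ we write $y_\nu=(\nu,y)$.

\section{Hecke operators and tautological classes}\label{heckesect}

The first two subsections recall Yun's construction \cite{Y1}. Short proofs are included
in order to fix signs and to make the hypothesis on $L$ explicit.

\subsection{Parahoric Higgs bundles}\label{parahoric}
An affine root is a function $\beta+n$ on $\ft_\IR$, with root space
$z^n\fg_\beta\subset\fg((z))$. Let $a_i$, $i\in I$, be the simple affine roots. Their
reflections $\sigma_i$ generate the Coxeter group $W_{\rm a}=\Lambda\rtimes W$.
A subset $J\subset I$ which generates a finite subgroup $W_J$ determines a standard
parahoric subgroup $\mathbf P_J\subset G((z))$, with reductive quotient $G_J$.

Let $\Aut$ be the group of changes of the formal coordinate $z$. Consider the stack of
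points $x\in C$ with a formal coordinate, together with a $G$-bundle on $C$ trivialized on
the formal disc at $x$. The group $G((z))\rtimes\Aut$ acts on it by regluing. Let $\Bun_J$
be its quotient by $\mathbf P_J\rtimes\Aut$. The Lie algebra of $\mathbf P_J$ and its
pronilpotent radical define vector bundles $\ad_J(E)\supset\ad_J^+(E)$ on $C$ for each point
$(x,E)$ of $\Bun_J$. The Killing form identifies the dual of $\ad^+_J(E)$ with $\ad_J(E)(x)$.

Let $M_J$ be the stack of triples $(x,E,\varphi)$, where $\varphi$ is a section of
$\ad_J(E)\otimes L$ whose characteristic lies in $A$. If $J$ is the set of finite simple
roots, then $M_J=M\times C$. Put $\wM=M_\emptyset$ and $M_i=M_{\{i\}}$. Thus $\wM$
classifies Higgs bundles with a point $x$ and a $B$-reduction of $E_x$ compatible with
$\varphi(x)$. Reduction modulo $\ad_J^+$ gives a map
\[
{\rm ev}_J:M_J\longrightarrow[\fg_J/G_J]_C,
\]
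where the target is the form of the adjoint quotient stack over $C$ twisted by $T_C$ and $L$.
The projection $\rho_J:\wM\to M_J$ is the pullback by ${\rm ev}_J$ of the
Grothendieck--Springer map of $G_J$.

\begin{lemm}\label{smoothev}
The map ${\rm ev}_J$ is smooth.
\end{lemm}

{\it Proof.}
The obstructions lie in the second hypercohomology group of the complex
$[\varphi,\cdot]:\ad_J^+(E)\to\ad_J^+(E)\otimes L$. By Serre duality, its dual consists of the
sections $\sigma$ of $\ad_J(E)\otimes L'$ which commute with $\varphi$, where
$L'=K_C\otimes L^{-1}(x)$. This line bundle has negative degree. Invariant polynomials are
integral on a parahoric Lie algebra, so their values on $\sigma$ are regular sections of
powers of $L'$. Hence $\sigma$ is nilpotent.

Suppose $\sigma\neq0$. At the generic point of $C$ its centralizer lies in its
Jacobson--Morozov parabolic subalgebra, which is proper. This subalgebra therefore contains
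$\varphi$. Projection to the Levi quotient lifts the characteristic of $\varphi$ to a rational
characteristic for a proper Levi subgroup. The lift is regular, because the map of adjoint
quotients is finite. This contradicts anisotropy.

\hfill $\Box$

Consequently all $M_J$ are smooth. Moreover, $\rho_J$ is proper and small, and over a dense
open substack it is a Galois cover with group $W_J$.

\subsection{The graded double affine Hecke algebra}\label{dahasect}
Let $R=\IC[\ft][k,u]$, with all generators in degree one. Identify an affine function
$\mu+n$ on $\ft$ with the element $\mu-nk$ of $R$. Then $W_{\rm a}$ acts on $R$, fixing $k$ and
$u$, and $t^\nu$ sends $Q(y)$ to $Q(y+k\nu)$. Let $\IH$ be the algebra generated by $R$ and
a copy of $\IC[W_{\rm a}]$, with simple reflections $s_i$, subject to
\be\label{eq:hecke}
s_ic=\sigma_i(c)\,s_i-u\,\frac{c-\sigma_i(c)}{a_i},\qquad c\in R.
\ee
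This is the graded double affine Hecke algebra. The multiplication map
$R\otimes\IC[W_{\rm a}]\to\IH$ is bijective \cite{Ch,Y1}. Applying \eqref{eq:hecke} along
a reduced word for $t^\nu$ gives the usual Dunkl--Cherednik formula: for $c\in\ft^*$ and
$\lambda\in\IC[\Lambda]$,
\be\label{eq:dunkl}
[\lambda,c]=k\,\theta_c(\lambda)-u\sum_{\beta\in\Phi^+}c(\beta^\vee)\,\delta_\beta(\lambda)\,s_\beta,
\ee
where
\[
\theta_c(t^\nu)=c(\nu)t^\nu,\qquad
\delta_\beta(t^\nu)=\frac{t^\nu-t^{s_\beta\nu}}{1-t^{-\beta^\vee}}.
\]

There is a homomorphism $R\to H^*(\wM)$ which doubles degrees. It sends a character of $T$
to the Chern class of the line bundle associated with the $B$-reduction, and it sends $k,u$
to the pullbacks of $c_1(T_C),c_1(L)$. The line bundle defined by the root space
$z^n\fg_\beta$ then has class $\beta-nk$. Let $\wK$ be the direct image of $\IC[\dim\wM]$
under $\wM\to A\times C$.

\begin{prop}[Yun]\label{yunaction}
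The action of $R$ extends to a homomorphism $\IH\to\End^*(\wK)$ with the following properties.

$(i)$ The operator $s_i$ commutes with all classes pulled back from $M_i$, and it fixes the
unit cohomology class.

$(ii)$ The operator $1+s_i$ is induced by the symmetric algebraic correspondence
$\wM\times_{M_i}\wM$.

$(iii)$ The idempotent $\eps=|W|^{-1}\sum_{w\in W}w$ has image $K\boxtimes\IC_C[1]$.
\end{prop}

{\it Proof.}
Since $\rho_J$ is small, $R\rho_{J*}\IC[\dim\wM]$ is the intermediate extension of the local
system of a $W_J$-cover. Deck transformations extend to it uniquely, and the invariant
summand is the constant sheaf. Direct image to $A\times C$ gives an action of $W_J$ on $\wK$.
By uniqueness these actions are compatible with inclusions of subsets $J$. Each Coxeter
relation takes place in some finite $W_J$, so $W_{\rm a}$ acts. Statements $(i)$ and $(iii)$
follow. Uniqueness also gives $1+s_i=\rho_i^*\rho_{i*}$, which is $(ii)$.

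It remains to check \eqref{eq:hecke}, and $R=R^{\sigma_i}\oplus a_iR^{\sigma_i}$. The
invariants are characteristic classes pulled back from $M_i$, so they commute with $s_i$.
Lusztig's realization of the graded Hecke algebra by equivariant endomorphisms of the
Grothendieck--Springer sheaf \cite{Lu}, applied in semisimple rank one, shows that
$s_ia_i+a_is_i$ is a universal constant times $u$. To find the constant, evaluate on the
unit class in the universal case. The Grothendieck--Springer space is a divisor of class
$u-a_i$ in a $\mathbb P^1$-bundle with relative cotangent class $a_i$. Hence
$\rho_{i*}a_i=-2u$, in agreement with \eqref{eq:hecke}.

\hfill $\Box$

\subsection{Commutation with tautological classes}\label{tautsect}
We pull back $\psi_Q(\gamma)$ and $\gamma$ to $\wM$ from $M$ and $C$ respectively.

\begin{lemm}\label{descent}
Let $Q\in\IC[\ft]^W$ be homogeneous of degree $m$, and let $i\in I$. There is an element
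$b\in R$ of degree $m-1$ such that $Q+kb$ is $\sigma_i$-invariant, and such that
$\psi_Q(\gamma)+b\gamma$ is pulled back from $\Bun_{\{i\}}$ for every $\gamma$.
\end{lemm}

{\it Proof.}
The homogeneous components of Chern characters of representations span $\IC[\ft]^W$. It is
therefore enough to treat the power series $Q=\ch V$ for a representation $V$ of $G$.
Choose a general point $v$ of the face $a_i=0$ of the fundamental alcove. The lattice
\[
V_v=\prod_{\mu(v)+n\geq0}z^nV_\mu\ \subset V((z))
\]
is stable under $\mathbf P_{\{i\}}\rtimes\Aut$, so it defines a vector bundle $\mathcal V_v$
on $\Bun_{\{i\}}\times C$.

Both $V_v$ and $V[[z]]$ contain $z^NV[[z]]$ for large $N$. The two quotients have
filtrations by $\IC[[z]]$-submodules, stable under $\mathbf P_\emptyset\rtimes\Aut$, whose
graded pieces are weight lines. Let $\iota$ be the section of
$\Bun_\emptyset\times C\to\Bun_\emptyset$ given by $x$. In $K$-theory, the difference between
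$\mathcal V_v$ and the bundle associated with $V$ is then a finite sum
$\sum\pm\iota_*\mathcal L_{\mu,n}$, where $c_1(\mathcal L_{\mu,n})=\mu-nk$. The normal bundle
of $\iota$ has class $k$, so the Grothendieck--Riemann--Roch theorem gives
\[
\int_C\ch(\mathcal V_v)\,\gamma=\psi_{\ch V}(\gamma)+b\gamma,\qquad
b=\frac{1-e^{-k}}{k}\sum\pm e^{\mu-nk}.
\]
The left hand side is pulled back from $\Bun_{\{i\}}$. Finally, the formal power series
$\ch V+kb$ telescopes to the character of $V_v/zV_v$. The weights of this space are the
affine weights $\mu+n$ with $0\leq\mu(v)+n<1$. They are permuted by $\sigma_i$, since
$\sigma_i$ fixes $v$.

\hfill $\Box$

\begin{lemm}\label{tautcomm}
For $Q\in\IC[\ft]^W$ and $X\in\IH$, the commutator $[X,Q]$ is divisible by $k$ in $\IH$, and
\be\label{eq:tautcomm}
[X,\psi_Q(\gamma)]=\gamma\cdot k^{-1}[X,Q]
\ee
as endomorphisms of $\wK$. Moreover, for $\lambda\in\IC[\Lambda]$,
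\be\label{eq:leading}
k^{-1}[\lambda,Q]\equiv\sum_a\frac{\partial Q}{\partial y_a}\,\theta_{y_a}(\lambda)
\pmod{(k,u)\IH}.
\ee
\end{lemm}

{\it Proof.}
The elements of $R$ commute with $Q$ and with $\psi_Q(\gamma)$. With $b$ as in
lemma (\ref{descent}), relation \eqref{eq:hecke} gives $[s_i,Q]=-k[s_i,b]$, while
proposition (\ref{yunaction}.$i$) gives $[s_i,\psi_Q(\gamma)]=-\gamma[s_i,b]$.
Since $k$ is central and is not a zero divisor in $\IH$, the map $k^{-1}[\,\cdot\,,Q]$ is a
well defined derivation of $\IH$. Both sides of \eqref{eq:tautcomm} are derivations in $X$,
and they agree on generators.

The quotient $\IH/u\IH$ is the semidirect product of $\IC[\ft][k]$ with $W_{\rm a}$. In this
quotient $[t^\nu,Q]=(Q(y+k\nu)-Q(y))t^\nu$, which implies \eqref{eq:leading}.

\hfill $\Box$

\section{Perverse degrees}\label{pervsect}

\subsection{Symbols}\label{symbols}
Put $\wK_j={}^p\mathcal H^j(\wK)$ and $\Gr\wK=\bigoplus\wK_j[-j]$. Choose an isomorphism
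$\wK\simeq\Gr\wK$ which induces the identity on perverse cohomology.

\begin{defi}\label{symboldef}
An element of $\End^*(\wK)$ has perverse degree at most $m$ if its component from the summand
$j$ to the summand $j'$ vanishes whenever $j'>j+m$. Its symbol of degree $m$ is the element of
$\End^*(\Gr\wK)$ formed by the components with $j'=j+m$. The same terms are used for $K$.
\end{defi}

Perverse sheaves have no extensions of negative degree. Hence an operator of cohomological
degree $m$ has perverse degree at most $m$. In particular, two splittings differ by the
identity plus an operator of perverse degree at most $-1$, so the definition is independent
of the splitting. Symbols are multiplicative. The group $W_{\rm a}$ has perverse degree at
most $0$. So do all classes pulled back from $C$, including $k$ and $u$, since they act on each
summand separately.

Let $\alpha=\psi_{(y,y)/2}(1)=\int_C\ch_2(\ad\CE)$. This is the Chern class of the
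determinant of cohomology of $\ad\CE$, so $-\alpha$ is relatively ample for $h$. The complex
$\wK$ is the direct image from $M\times C$ of the intermediate extension of a local system
with finite monodromy. Theorem (\ref{saito}) therefore applies to $\wK$ and $-\alpha$.
In particular the degree two symbol $\bfe$ of $\alpha$ belongs to a unique $\fsl_2$-triple
$(\bfe,\bfh,\bff)$ on $\Gr\wK$ in which $\bfh$ acts on $\wK_j$ by $j$. This triple commutes
with $W$ and with $H^*(C)$.

\subsection{A positivity argument}\label{possect}
For the stable part of $\wK$, the next result is contained in \cite{Y2}.

\begin{prop}\label{degreeone}
$(i)$ Every $c\in\ft^*$ has perverse degree at most one.

$(ii)$ The lattice $\Lambda$ acts semisimply on each $\wK_j$.
\end{prop}

{\it Proof.}
Fix $\nu\in\Lambda$. Let $Y$ be the degree two symbol of $y_\nu$, and $t$ the degree zero
symbol of $t^\nu$. Both are morphisms of perverse sheaves. We must show that $Y=0$ and that
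$t$ is semisimple. This can be tested on the finite dimensional spaces $V=V_Z$ of
appendix (\ref{hodgeapp}).

Put $\ell=-\bfe$. By lemma (\ref{tautcomm}), $[t^\nu,\alpha]-y_\nu t^\nu$ is the image of an
element of $k\,\IC[W_{\rm a}]+u\,\IC[W_{\rm a}]$. By \eqref{eq:dunkl} the same holds for
$[t^\nu,y_\nu]$. Taking symbols of degree two yields
\[
t\ell t^{-1}=\ell-Y,\qquad tYt^{-1}=Y.
\]
Consider the pencil $\ell_\tau=\ell-\tau Y$. It has the hard Lefschetz property for all but
finitely many $\tau\in\IC$, including $\tau=0$. Let $\ell^\vee_\tau$ be the unique operator of
degree $-2$ with $[\ell_\tau,\ell_\tau^\vee]=\bfh$. It depends rationally on $\tau$. Since
$t\ell_\tau t^{-1}=\ell_{\tau+1}$, also $t\ell^\vee_\tau t^{-1}=\ell^\vee_{\tau+1}$. Therefore
the rational function
\[
\phi(\tau)=\tr_V(Y\ell_\tau^\vee)
\]
has period one, and must be constant.

Write $\ell^\vee=\ell^\vee_0$, and let $X$ be the derivative of $\ell_\tau^\vee$ at zero.
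Differentiation gives $[\ell,X]=[Y,\ell^\vee]$. Cup products of even classes commute, so $Y$
is a highest weight vector of weight two for the adjoint action of $(\ell,\bfh,\ell^\vee)$.
Hence $-\frac12(\ad\ell^\vee)^2Y$ solves the same equation as $X$. The map $\ad\ell$ is
injective in weight $-2$, so $X=-\frac12(\ad\ell^\vee)^2Y$. By lemma (\ref{adjoint}) this is
the adjoint $Y^\dagger$ for a positive definite Hermitian form. Thus
\[
0=\phi'(0)=\tr_V(YY^\dagger),
\]
and $Y=0$. The functions $y_\nu$ span $\ft^*$, which proves $(i)$.

By proposition (\ref{yunaction}.$ii$), each involution $s_i$ is a morphism of Hodge
structures on $V$, and is self-adjoint for the duality pairing. So $t$ preserves the Hodge
structure and the pairing. It commutes with $\ell$ because $Y=0$. Lemma (\ref{adjoint}) shows
that $t$ is unitary, hence semisimple.

\hfill $\Box$

\subsection{Logarithms of Hecke operators}\label{logsect}
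For $\nu\in\Lambda$, let $N_\nu$ be the logarithm of the unipotent part of $t^\nu$ in the
finite dimensional algebra $\End^0(\wK)$. These operators commute and are additive in $\nu$,
so the definition extends linearly to $\nu\in\ft$. One has $wN_\nu w^{-1}=N_{w\nu}$ for
$w\in W$. By proposition (\ref{degreeone}.$ii$) each $N_\nu$ acts as zero on perverse
cohomology. It therefore has perverse degree at most $-1$.

Let $\bar p_\nu$ be the symbol of $N_\nu$ in degree $-1$, and $\bar c$ the symbol of
$c\in\ft^*$ in degree $1$. Abbreviate $N_a=N_{\nu_a}$ and $\bar p_a=\bar p_{\nu_a}$. Let
$\Pi_\beta$ be the spectral projector of $\Gr\wK$ onto the fixed part of $t^{\beta^\vee}$.
The next lemma is the familiar passage from the trigonometric to the rational Cherednik
relations \cite{Ch,EG,OY}, carried out at all eigenvalues of $\Lambda$ at once.

\begin{lemm}\label{rational}
$(i)$ On $\Gr\wK$ the operators $\bar c$ commute with each other, and so do the
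$\bar p_\nu$. Both families commute with $\Lambda$, and $W$ conjugates them by its reflection
representation. Moreover
\be\label{eq:rational}
[\bar p_\nu,\bar c]=c(\nu)\,k-u\sum_{\beta\in\Phi^+}\beta(\nu)\,c(\beta^\vee)\,\Pi_\beta s_\beta.
\ee

$(ii)$ If $Q\in\IC[\ft]^W$ is homogeneous of degree $m$, then on $\wK$
\be\label{eq:Npsi}
[N_\nu,\psi_Q(\gamma)]=\gamma\,(\partial_\nu Q+X),
\ee
where $X\in(k,u)\IH$ is homogeneous of degree $m-1$. In particular $X$ has perverse degree at
most $m-2$.
\end{lemm}

{\it Proof.}
Let $\Sigma$ be the spectrum of the image of $\IC[\Lambda]$ in $\End^0(\wK)$. It is a finite
$W$-stable set of characters of $\Lambda$. By linearity assume $\nu\in\Lambda$. Choose
$\lambda_\nu\in\IC[\Lambda]$ whose Taylor series at each $\chi\in\Sigma$ agrees to a
sufficiently high order with that of $\log(t^\nu/\chi(\nu))$. Then $\lambda_\nu$ acts as
$N_\nu$, and $\theta_c(\lambda_\nu)$ acts as the scalar $c(\nu)$.

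Equation \eqref{eq:Npsi} now follows from lemma (\ref{tautcomm}). Each term of $X$ contains at
most $m-2$ factors from $\ft^*$, so the bound on its perverse degree follows from
proposition (\ref{degreeone}.$i$).

The commutation rules with $W$ and $\Lambda$ in $(i)$ are the degree one symbols of
\eqref{eq:hecke} and \eqref{eq:dunkl}, together with the properties of $N_\nu$ noted above.
To obtain \eqref{eq:rational}, evaluate $\delta_\beta(\lambda_\nu)$ at $\chi\in\Sigma$.
If $\chi(\beta^\vee)\neq1$, the value is zero, since $\lambda_\nu$ vanishes on $\Sigma$.
If $\chi(\beta^\vee)=1$, then $s_\beta$ fixes $\chi$. Near $\chi$ the numerator of
$\delta_\beta(\lambda_\nu)$ agrees to high order with $\beta(\nu)\log t^{\beta^\vee}$, so the
value is $\beta(\nu)$. As $\Lambda$ acts semisimply on $\Gr\wK$, the symbol of
$\delta_\beta(\lambda_\nu)$ is $\beta(\nu)\Pi_\beta$. Hence \eqref{eq:rational} is the degree
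zero symbol of \eqref{eq:dunkl} for $\lambda=\lambda_\nu$.

\hfill $\Box$

\section{The Hamiltonian action}\label{hamsect}

\subsection{Symmetric ordering}\label{ordering}
The right hand side of \eqref{eq:rational} is a multiple of the point class
$\omega\in H^2(C)$, which is central and has square zero. This makes it possible to remove
all ordering ambiguities. A noncommutative polynomial in the letters $y_a,p_a$ will be called
palindromic if it is unchanged when every word is written backwards.

\begin{lemm}\label{palindrome}
If $U$ is palindromic, then $\eps\,U(\bar y,\bar p)\,\eps$ depends only on the image of $U$ in
the commutative ring $\IC[\ft\times\ft]$.
\end{lemm}

{\it Proof.}
Let $U=\mathsf m+\mathsf m^{\rm rev}$ for a word $\mathsf m=\mathsf a\,vv'\,\mathsf b$, where
$v,v'$ are letters. It suffices to show that interchanging $v$ and $v'$ has no effect.
The change is
\[
\eps\big(\mathsf a\,[\bar v,\bar v']\,\mathsf b-
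\mathsf b^{\rm rev}\,[\bar v,\bar v']\,\mathsf a^{\rm rev}\big)\eps.
\]
The commutator is $\omega$ times a linear combination of $1$ and the $\Pi_\beta s_\beta$.
Since $\omega^2=0$, the remaining letters may be treated as commuting. The contribution of
$1$ then vanishes. The projector $\Pi_\beta$ commutes with the letters and with $s_\beta$,
and $\eps s_\beta=s_\beta\eps=\eps$. Moving $s_\beta$ to the right in the first term, and to
the left in the second, gives
\[
\omega\,\eps\,\mathsf a\,\Pi_\beta s_\beta\,\mathsf b\,\eps
=\omega\,\eps\,\Pi_\beta\,\mathsf a\,s_\beta(\mathsf b)\,\eps
=\omega\,\eps\,\mathsf b\,\Pi_\beta s_\beta\,\mathsf a\,\eps.
\]
So these contributions vanish as well.

\hfill $\Box$

By proposition (\ref{yunaction}.$iii$) and the K\"unneth formula,
\[
\eps\End^*(\Gr\wK)\,\eps=\End^*(\Gr K)\otimes H^*(C).
\]

\begin{defi}\label{Ddef}
For $F\in\CO$ let $\widehat F$ be the noncommutative polynomial obtained by averaging each
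monomial over all orderings of its letters. Define
\[
D_F=\eps\,\widehat F(\bar y,\bar p)\,\eps\ \in\End^*(\Gr K)\otimes H^*(C),\qquad
D_F(\gamma)=\int_CD_F\,\gamma.
\]
\end{defi}

Note that $D_F$ has even total degree. Let $\fsl_2$ act on $\IC[\ft\times\ft]$ by Poisson
bracket with the functions $\frac12(y,y)$, $(y,p)$ and $-\frac12(p,p)$.

\begin{lemm}\label{Dprops}
$(i)$ For $F,F'\in\CO$ one has $D_{FF'}=\frac12(D_FD_{F'}+D_{F'}D_F)$.

$(ii)$ The map $F\mapsto D_F$ intertwines the action of $\fsl_2$ on $\CO$ with the adjoint
action of $(\bfe,\bfh,\bff)$.
\end{lemm}

{\it Proof.}
Since $F$ is invariant, $\widehat F(\bar y,\bar p)$ commutes with $\eps$. The polynomial
$\frac12(\widehat F\widehat{F'}+\widehat{F'}\widehat F)$ is palindromic with commutative image
$FF'$. So $(i)$ follows from lemma (\ref{palindrome}).

The finite dimensional space $\End^*(\Gr\wK)$ is a representation of $(\bfe,\bfh,\bff)$,
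whose weights are the perverse degrees. Clearly $[\bfe,\bar y_a]=0$. Equation
\eqref{eq:Npsi} for $Q=\frac12(y,y)$ gives $[\bfe,\bar p_a]=-\bar y_a$. The map $\ad\bfe$ is a
bijection from weight $-1$ to weight $1$, and $\bar y_a$ is a highest weight vector of weight
one. It follows that
\[
[\bff,\bar y_a]=-\bar p_a,\qquad[\bff,\bar p_a]=0.
\]
These formulas coincide with the Poisson action on $y_a,p_a$. Averaging over orderings
commutes with derivations which are linear in the letters, and $\eps$ commutes with the
triple. This proves $(ii)$.

\hfill $\Box$

\subsection{The bracket relation}\label{bracketsect}
We can now establish the main result.

{\it Proof of Theorem (\ref{mainthm}).}
Statement $(i)$ is immediate from definition (\ref{Ddef}). For $Q\in\IC[\ft]^W$, the class
$Q(y)$ on $\wM$ is the pullback of $Q(\CE)$ from $M\times C$. Hence
$\int_C\eps Q(y)\eps\,\gamma=\psi_Q(\gamma)$ as endomorphisms of $K$, and $(ii)$ follows from
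proposition (\ref{degreeone}.$i$). In particular $D_{(y,y)/2}(1)$ is the operator $\bfe$ of
section (\ref{symbols}), acting on $\Gr K$. Applying $\ad\bff$ once and twice, and using
lemma (\ref{Dprops}.$ii$), gives $(iv)$.

In order to prove $(iii)$, work in the algebra $\End^*(\Gr K)\otimes H^*(C\times C)$. Let
$D_F^{(1)}$ and $D_F^{(2)}$ be the two pullbacks of $D_F$, and let $\Delta$ be the class of the
diagonal. It is central, and $\Delta D_F^{(1)}=\Delta D_F^{(2)}$. Let $\CP'\subset\CO$ be the
vector space of all $F'$ such that
\be\label{eq:twopoint}
[D_F^{(1)},D_{F'}^{(2)}]=\Delta\,D^{(1)}_{\{F,F'\}}\qquad\text{for every }F\in\CO.
\ee
By Poincar\'e duality on the second factor, \eqref{eq:twopoint} is equivalent to
\be\label{eq:onepoint}
[D_F,D_{F'}(\gamma)\otimes1]=D_{\{F,F'\}}\,\gamma\qquad\text{for all }F,\gamma.
\ee
By duality on both factors it is equivalent to \eqref{eq:main}. We show in four steps that
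$\CP\subset\CP'$.

{\bf Step 1.} $\CP'$ contains $Q(y)$ for $Q\in\IC[\ft]^W$. Let $Q$ be homogeneous of degree
$m$, and let $F$ have bidegree $(m',l')$. The operator $\eps\widehat F(y,N)\eps$ has perverse
degree at most $m'-l'$, with symbol $D_F$. On $K\boxtimes\IC_C$ the class $\psi_Q(\gamma)$ has
perverse degree at most $m$, by $(ii)$. Therefore the left hand side of \eqref{eq:onepoint} is
the symbol of degree $m+m'-l'$ of
\[
[\eps\widehat F(y,N)\eps,\psi_Q(\gamma)]=\eps\,[\widehat F(y,N),\psi_Q(\gamma)]\,\eps.
\]
Expand the right hand side by the Leibniz rule. The $y_a$ commute with $\psi_Q(\gamma)$, and
by \eqref{eq:Npsi} each occurrence of $N_a$ is replaced in turn by
$\gamma(\partial Q/\partial y_a+X)$. The terms containing $X$ have smaller perverse degree and
do not contribute. Write $\partial Q/\partial y_a$ in symmetrized form. The remaining terms
are $\gamma$ times a palindromic polynomial with commutative image
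\[
\sum_a\frac{\partial F}{\partial p_a}\frac{\partial Q}{\partial y_a}=\{F,Q\}.
\]
Lemma (\ref{palindrome}) identifies the symbol with $D_{\{F,Q\}}\gamma$.

{\bf Step 2.} $\CP'$ contains $Q(p)$. By lemma (\ref{Dprops}.$ii$), the difference of the two
sides of \eqref{eq:twopoint} is an $\fsl_2$-equivariant bilinear function of $(F,F')$. Its
right kernel $\CP'$ is therefore stable under $\fsl_2$. The $m$-th power of the lowering
operator sends $Q(y)$ to $(-1)^mm!\,Q(p)$.

{\bf Step 3.} $\CP'$ is closed under multiplication. Write $X\circ X'=\frac12(XX'+X'X)$.
For $F',F''\in\CP'$, lemma (\ref{Dprops}.$i$) gives
\[
\begin{aligned}
[D_F^{(1)},D^{(2)}_{F'F''}]
&=\Delta\big(D^{(1)}_{\{F,F'\}}\circ D^{(2)}_{F''}+D^{(2)}_{F'}\circ D^{(1)}_{\{F,F''\}}\big)\\
&=\Delta\,D^{(1)}_{\{F,F'\}F''+F'\{F,F''\}}
=\Delta\,D^{(1)}_{\{F,F'F''\}}.
\end{aligned}
\]

{\bf Step 4.} $\CP'$ is closed under the Poisson bracket. For $F',F''\in\CP'$ we already know
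that $D_{\{F',F''\}}(\gamma)=[D_{F'}(1),D_{F''}(\gamma)]$. The Jacobi identity and
\eqref{eq:onepoint} then give
\[
[D_F,D_{\{F',F''\}}(\gamma)\otimes1]
=\big(D_{\{\{F,F'\},F''\}}-D_{\{\{F,F''\},F'\}}\big)\gamma
=D_{\{F,\{F',F''\}\}}\,\gamma.
\]
This completes the proof.

\hfill $\Box$

{\it Proof of Corollary (\ref{fibercoro}).}
Restrict the operators to $S$ and take cohomology. The element $e^{\bfe}e^{-\bff}e^{\bfe}$ of
$SL_2$ acts on the coordinates by $y_a\mapsto p_a$ and $p_a\mapsto-y_a$. The second assertion
is therefore a consequence of lemma (\ref{Dprops}.$ii$).

\hfill $\Box$

\section{Tautological rings and character varieties}\label{applications}

\subsection{The Chern filtration}\label{chernsect}
As in \cite{HMMS}, the two filtrations will be compared by means of the eigenvalues of a
single operator.

{\it Proof of Theorem (\ref{PCthm}).}
Consider
\[
H=\int_C\eps\sum_a\Big(y_aN_a+\tfrac12[N_a,y_a]\Big)\eps\ \in\End^0(K).
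\]
Its symbol is $\bfh$, by theorem (\ref{mainthm}.$iv$). Hence $P_jH^*(M_S)$ is the sum of the
generalized eigenspaces of $H$ with eigenvalue at most $j$. It suffices to prove that
\be\label{eq:eigen}
H\Psi\equiv(m-d)\Psi\pmod{\CT_{m-1}}
\ee
for every product $\Psi=\psi_{Q_1}(\gamma_1)\cdots\psi_{Q_n}(\gamma_n)$ in which the $Q_l$ are
homogeneous of total degree $m$. Indeed, $\CT$ is then $H$-stable, and $\CT_m$ is the sum of
its generalized eigenspaces with eigenvalue at most $m-d$.

Let $\wM_S$ be the part of $\wM$ over $S$. Let $\wT_m\subset H^*(\wM_S)$ be spanned by the
classes $\Psi'\,c(y)\,\eta$ with $c\in\IC[\ft]$, $\Psi'\in\CT_{m-\deg c}$ and $\eta\in H^*(C)$.
This filtration is multiplicative. We first record two properties of it.

Write each tautological factor as $(\psi_Q(\gamma)+b\gamma)-b\gamma$, using
lemma (\ref{descent}). The first summand commutes with $s_i$, and the second has smaller
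degree. On the image of $R$, the operator $s_i$ acts by
\be\label{eq:polyrep}
c\longmapsto c-(a_i+u)\frac{c-\sigma_i(c)}{a_i},
\ee
which does not raise the degree in $y$. It follows that $W_{\rm a}$ preserves each $\wT_m$, and
that it fixes $\Psi$ modulo $\wT_{m-1}$.

Next, formula \eqref{eq:polyrep} defines the polynomial representation of $\IH$ on $R$. An
element of $R$ is fixed by it exactly when it is $\sigma_i$-invariant. So $\eps$ maps $R$ into
$\IC[\ft]^W[k,u]$, without raising the degree in $y$. Since $\eps$ commutes with tautological
classes, $\int_C\eps$ maps $\wT_m$ into $\CT_m$.

Now $N_a$ annihilates the unit class, which is fixed by $\Lambda$. Apply \eqref{eq:Npsi} to
each factor of $\Psi$. The error terms in $N_a\Psi$ lie in $\wT_{m-2}$, so Euler's identity gives
\[
\sum_ay_aN_a\Psi\equiv\sum_l(\deg Q_l)\,\psi_{Q_1}(\gamma_1)\cdots
\big(Q_l(y)\gamma_l\big)\cdots\psi_{Q_n}(\gamma_n)\pmod{\wT_{m-1}}.
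\]
The map $\int_C\eps$ sends the right hand side to $m\Psi$.

The remaining term is computed from \eqref{eq:dunkl}. Modulo $\wT_{m-1}$, the group algebra
acts on $\Psi$ through the trivial character. This character belongs to the set $\Sigma$ in the
proof of lemma (\ref{rational}), so $\delta_\beta(\lambda_\nu)s_\beta$ acts as $\beta(\nu)$.
Since $\sum_ay_a(\beta^\vee)\beta(\nu_a)=2$, we obtain
\[
\tfrac12\sum_a[N_a,y_a]\Psi\equiv\big(\tfrac12rk-|\Phi^+|u\big)\Psi\pmod{\wT_{m-1}}.
\]
The integral of the coefficient over $C$ is $r(1-g)-|\Phi^+|\deg L=-d$. This proves
\eqref{eq:eigen}.

\hfill $\Box$

\subsection{Tautological relations}\label{relsect}
By theorem (\ref{PCthm}), $\Gr\CT$ embeds in $\Gr^PH^*(M_S)$. Under this embedding,
multiplication by $\psi_Q(\gamma)$ becomes $D_{Q(y)}(\gamma)$.

{\it Proof of Corollary (\ref{relcoro}).}
We show that the map $\mathfrak F\to\Gr^PH^*(M_S)$ intertwines $\mathbf F$ with $\bff$.
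Since $\bar p_a\cdot1=0$, one has $\bff\cdot1=0$. Theorem (\ref{mainthm}) gives
\[
[\bff,D_Q(\gamma)]=-D_{(p,\nabla Q)}(\gamma),\qquad
[[\bff,D_Q(\gamma)],D_{Q'}(\gamma')]=-D_{(\nabla Q,\nabla Q')}(\gamma\gamma').
\]
It remains to evaluate the first commutator on the unit class. This class is fixed by
$\Pi_\beta s_\beta$, so \eqref{eq:rational} shows that $\bar p_\nu$ acts on polynomials in
$\bar y$ as the Dunkl operator
\[
c\longmapsto k\,\partial_\nu c-u\sum_{\beta\in\Phi^+}\beta(\nu)\frac{c-s_\beta(c)}{\beta}.
\]
The function $(\nabla\beta,\nabla Q)$ changes sign under $s_\beta$. Using
lemma (\ref{palindrome}), we find
\[
D_{(p,\nabla Q)}\cdot1=\tfrac12\,\eps\sum_a\bar p_a\,\frac{\partial Q}{\partial y_a}(\bar y)\cdot1
=\big(\tfrac12k\,\nabla^2Q-u\,Q^\natural\big)(\bar y)\cdot1.
\]
Integration against $\gamma$ gives the first line of \eqref{eq:diffop}. These commutators and
values determine $\bff$ on every product of tautological classes. Hence the map intertwines
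the two operators, and its kernel is $\mathbf F$-stable.

Finally, the unit class is a lowest weight vector of weight $-d$ in a finite dimensional
representation of $\fsl_2$. It is therefore annihilated by $\bfe^{d+1}$.

\hfill $\Box$

\subsection{Generic character varieties}\label{charsect}
We use the main theorem of \cite{Su} in the following form. For a nonempty character variety
with generic semisimple local monodromies, the tame nonabelian Hodge homeomorphism identifies
the perverse filtration of the Hitchin map with the weight filtration, after doubling the
index. Generic means that no product of conjugates of the local monodromies in a proper Levi
subgroup has trivial image in its abelianization.

{\it Proof of Corollary (\ref{charcoro}).}
Take $L=K_C(x_1+\cdots+x_n)$, whose degree is at least $2g$. Let $S$ be the affine space of
characteristics whose residue at $x_i$ is the image of $\xi_i$ in $\fc$. Suppose a point of $S$
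lifts to a proper Levi subgroup, which we may take to be maximal. The corresponding
fundamental weight $\varpi$ then produces a meromorphic one-form with residues
$\varpi(w_i\xi_i)$. This contradicts the residue theorem, so $S\subset A$. The hypothesis on
the $\xi_i$ also implies that the classes of $\exp\xi_i$ are generic.

The residue map $M\to[\fg/G]^n$ is smooth. Indeed, by Serre duality its obstruction space is
dual to the Lie algebra of the automorphism group of the Higgs bundle, which vanishes. Since
the $\xi_i$ are regular, $M\to\fc^n$ is smooth along $M_S$. By properness of $h$, the complex
$K$ and its summands $K_j$ are locally acyclic over $\fc^n$ near $S$. Hence each
$K_j|_S[-nr]$ is perverse. Thus $P_\bullet$ is, up to a shift of index, the perverse filtration
of the map $M_S\to S$ itself.

Up to a constant rescaling of the Higgs field, the coarse space of $M_S$ is the Dolbeault
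space which corresponds to $M_{\rm B}$. The parabolic weights are zero, because the
monodromies $\exp\xi_i$ have positive real eigenvalues. The result follows from
corollary (\ref{fibercoro}) and the theorem of \cite{Su}.

\hfill $\Box$

\appendix
\section{Hodge--Riemann relations}\label{hodgeapp}

This appendix states the Hodge theory used in section (\ref{pervsect}). The following is
\cite[Th\'eor\`eme 5.3.1]{Sa}.

\begin{theo}[Saito]\label{saito}
Let $\pi$ be a projective morphism of complex varieties with a relatively ample class
$\ell$. Let $\mathcal N$ be a polarized pure Hodge module on its source, and put
$\mathcal N_j={}^p\mathcal H^j(R\pi_*\mathcal N)$. Then each $\mathcal N_j$ is a pure Hodge
module, and $\ell^j:\mathcal N_{-j}\to\mathcal N_j$ is an isomorphism for $j\geq0$. The duality
pairing, composed with $\ell^j$ and multiplied by the standard sign, polarizes the primitive
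part of $\mathcal N_{-j}$.
\end{theo}

Each $\mathcal N_j$ is a direct sum of intermediate extensions, indexed by their irreducible
supports $Z$. Let $V_Z=\bigoplus_jV_j$ be the sum of the fibers, at a general point of $Z$, of
the local systems belonging to the summands with support $Z$. Morphisms of perverse sheaves
between the $\mathcal N_j$ act on the spaces $V_Z$, and are determined by these actions.

On $V=V_Z$ there is an $\fsl_2$-triple $(\ell,\bfh,\ell^\vee)$. Let $\mathsf w$ be its Weyl
element and $\mathsf C$ the Weil operator. Insert in the duality pairing the usual signs,
which depend only on $j$, and call the result $\mathsf S$. Cup product with any class of degree
two is then skew for $\mathsf S$. The polarization statement of theorem (\ref{saito}) says that
\[
\langle v,v'\rangle=\mathsf S(v,\mathsf C\mathsf w\,\overline{v'})
\]
is a positive definite Hermitian form, after a constant normalization. Some sign conventions
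replace $\mathsf w$ by $\mathsf w^{-1}$, which makes no difference below.

\begin{lemm}\label{adjoint}
$(i)$ A graded automorphism of the real Hodge structure $V$ which preserves the duality
pairing and commutes with $\ell$ is unitary.

$(ii)$ Let $Y:V_j\to V_{j+2}$ be induced by a real linear combination of first Chern classes
of line bundles. Then $Y^\dagger=-\frac12(\ad\ell^\vee)^2Y$.
\end{lemm}

{\it Proof.}
An automorphism as in $(i)$ commutes with $\ell$ and $\bfh$, hence with $\ell^\vee$ and
$\mathsf w$. It also commutes with $\mathsf C$ and with complex conjugation. So it preserves
$\langle\ ,\ \rangle$.

The operator $Y$ is real and skew for $\mathsf S$. It commutes with $\mathsf C$, being of type
$(1,1)$. Therefore $Y^\dagger=-\mathsf w^{-1}Y\mathsf w$. Moreover $Y$ has weight two and
commutes with $\ell$. On such a highest weight vector, both $\mathsf w$ and $\mathsf w^{-1}$ act
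as $\frac12(\ad\ell^\vee)^2$.

\hfill $\Box$

\end{document}
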